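# Almost convex soluble groups of exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct soluble groups of exponential growth, including polycyclic ones, that are almost convex in Cannon's sense. For every $m\ge2$ we obtain an almost convex group of type $F_m$ that is not of type $FP_{m+1}$. We also show that having an almost convex generating set is not a quasi-isometry invariant, even among polycyclic groups.

## 1. Introduction

Let $G$ be a group with a finite symmetric generating set $\Sigma$, word length $|\cdot|$, word metric $d$ and balls $B(R)$ about the identity. The pair $(G,\Sigma)$ is *almost convex* if for each $k$ there is $N(k)$ such that, for every $R$, any two elements of $B(R)$ at distance at most $k$ are joined in $B(R)$ by a path of length at most $N(k)$.

Cannon [C] introduced this condition. He showed that the case $k=2$ implies the others, and that the condition implies finite presentability. It depends on $\Sigma$ (Thiel [T]). We call $G$ *almost convex* if $(G,\Sigma)$ is almost convex for some $\Sigma$.

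### Previous results

*Soluble groups.* Various virtually nilpotent groups are almost convex [C, SS]. In exponential growth, all results known to me are negative. The following groups have no almost convex generating set:

- cocompact lattices in Sol (Cannon–Floyd–Grayson–Thurston [CFGT]);
- $BS(1,p)$ with $|p|>1$ (Miller–Shapiro [MS]);
- a large class of abelian-by-cyclic groups (Warshall [W1]);
- groups $M\rtimes\mathbb Z^l$ where $M$ has two valuations that $\mathbb Z^l$ shifts by opposite nonzero characters (Warshall [W2]);
- $\mathbb Z^n\rtimes_A\mathbb Z$ where $A\in SL_n(\mathbb Z)$ has an eigenvalue off the unit circle (Bregman [Br]).

*Finiteness properties.* Elder [E] proved that the stronger falsification by fellow traveler property implies type $F_3$. He left open the extension to almost convex groups. Elder and Hermiller [EH] showed that Stallings' group, which is not $FP_3$, fails to be almost convex for a particular generating set.

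*Quasi-isometries.* Hermiller and Meier [HM] placed the almost convex groups inside a larger quasi-isometry invariant class. Thiel's example does not decide whether the *existence* of an almost convex generating set is invariant, and to my knowledge this has remained open.

### New results

**Main Theorem.**

1. *There is an almost convex polycyclic group $\mathbb Z^6\rtimes\mathbb Z^2$ of exponential growth.*
2. *For every $m\ge2$ there is an almost convex metabelian group of type $F_m$ that is not of type $FP_{m+1}$. For $m=2$ one can take Baumslag's group $\mathbb F_2[t^{\pm1},(1+t)^{-1}]\rtimes\mathbb Z^2$.*
3. *For distinct primes $p_1,\dots,p_k$ with $k\ge2$, the group $\mathbb Z[1/(p_1\cdots p_k)]\rtimes\langle p_1,\dots,p_k\rangle$ is almost convex.*
4. *There are two quasi-isometric polycyclic groups, one of which is almost convex while the other has no almost convex generating set.*

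The examples are arithmetic. Let $K$ be a global field, and let $S=\{1,\dots,n\}$ be a finite nonempty set of places containing all the archimedean ones. Write $K_i$ for the completions, $|\cdot|_i$ for the normalized absolute values, and $\mathcal O$ for the ring of $S$-integers. Put
$$E=\prod_{i\in S}K_i,\qquad V=\Big\{v\in\mathbb R^n:\sum v_i=0\Big\},\qquad \lambda(q)=(\log|q|_i)_{i\in S}.$$
We use two standard facts [We]. The ring $\mathcal O$ is discrete and cocompact in $E$. The map $\lambda:\mathcal O^\times\to V$ has finite kernel, and its image $\Lambda$ is a lattice in $V$ (the unit theorem). Note also that each $|\cdot|_i^{1/2}$ satisfies the triangle inequality.

**Theorem A.** *Suppose that $n\ge3$ and that one of the following holds:*

*(a) $\Lambda\subset c\,\mathbb Z^n$ for some real $c>0$;*

*(b) $K$ has at most two archimedean places.*

*Then $G=\mathcal O\rtimes Q$ is almost convex for every finite-index subgroup $Q\le\mathcal O^\times$.*

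The bound $n\ge3$ is sharp, since $n=2$ gives groups such as $BS(1,p)$, lattices in Sol and lamplighter groups.

**Theorem B.** *Let $K$ be $\mathbb Q(\zeta_7)$ or a cyclic cubic field, let $\mathcal O$ be its ring of integers, and let $\tau$ be an automorphism of $K$ of order $3$. Then $H=\mathcal O\rtimes(\mathcal O^\times\rtimes\langle\tau\rangle)$ has no almost convex generating set.*

### Method

For suitable generators, word length is within a constant of the length of a shortest path in $V$ that visits $n$ given half-spaces. Descriptions of this kind appear in [CR, ST]. We are free to choose the norm on $V$, provided that its unit ball is a rational polytope.

The classical obstruction to almost convexity is a shortest loop that can be traversed in only two ways. Our first norm removes it by making all orders of visiting the half-spaces equally good for closed loops. The choice was suggested by Balitskiy's work [Ba] on Minkowski billiards for the simplex and the permutohedron. In Theorem B the norm is forced to be both $\tau$-invariant and rational, and these two constraints bring the obstruction back.

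Throughout, $a^\pm=\max(\pm a,0)$.

## 2. Word length

Fix a norm on $V$. For $h\in[0,\infty)^n$ and $v\in V$, let $L(h,v)$ be the least length of a path from $0$ to $v$ that meets every half-space $\{w:w_i\ge h_i\}$. The function $L$ is positively homogeneous and $1$-Lipschitz in $v$. It is nondecreasing in $h$, and inserting out-and-back detours shows that it is Lipschitz in $h$. It is unchanged if each $h_i$ is replaced by $\max(h_i,v_i)$.

Call the norm *admissible* if its unit ball is a polytope whose vertices lie in $c\Lambda$ for some real $c>0$, and no vertex has a zero coordinate at an archimedean place.

Multiplication in $G$ is $(x,q)(x',q')=(x+qx',qq')$. For $x\in E$ put $h(x)=((\log|x_i|_i)^+)_{i\in S}$.

**Proposition 1.** *After rescaling a given admissible norm, there is a finite symmetric generating set $\Sigma$ of $G$ for which*
$$|(x,q)|=L(h(x),\lambda(q))+O(1).$$

*Proof.* Rescale so that the vertices of the unit ball lie in $\lambda(Q)$ and the finite set $U=\{q\in Q:\|\lambda(q)\|\le1\}$ generates $Q$. Let $D=\{x\in E:|x_i|_i\le1\text{ for all }i\}$. Choose a compact set $\Omega\ni0$ with $\mathcal O+\Omega=E$. Then
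$$F=\mathcal O\cap(D+U\Omega-\Omega)$$
is finite. Let $\Sigma$ consist of the elements of $F\times U$ and their inverses.

**Upper bound.** Take an optimal polygonal path with one designated corner for each $i$. Move each corner by $O(1)$ to a point of $\lambda(Q)$, without decreasing its designated coordinate.

Any $w\in\lambda(Q)$ is a sum of at most $\|w\|+O(1)$ elements of $\lambda(U)$: write $w$ as a nonnegative combination of vertices with total weight $\|w\|$, round the weights down, and correct the bounded error. Since $\ker\lambda$ is finite, we obtain $1=q_0,\dots,q_m=q$ with
$$q_t^{-1}q_{t+1}\in U,\qquad m\le L(h(x),\lambda(q))+O(1),$$
and times $t_i$ such that $|x|_i\le|q_{t_i}|_i$. Put $q_{m+1}=q$.

For $0\le t\le m+1$, let $y_t\in E$ have $i$th coordinate $x$ if $t_i<t$, and $0$ otherwise. Then $y_{t+1}-y_t\in q_tD$. Choose $x_t\in\mathcal O\cap(y_t+q_t\Omega)$, with $x_0=0$ and $x_{m+1}=x$. We have $q_t^{-1}(x_{t+1}-x_t)\in F$. So the elements $(x_t,q_t)$ form a path of length $m+1$ from the identity to $(x,q)$. In particular, $\Sigma$ generates $G$.

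**Lower bound.** Take a word of length $m\ge1$ for $(x,q)$, with prefixes $(x_t,q_t)$. Then $x=\sum_{t<m}q_ta_t$, with the $a_t$ in a fixed finite set. Let $\gamma:[0,m]\to V$ interpolate the points $\lambda(q_t)$ linearly. Its speed is at most $1$.

For nonarchimedean $i$ we have $\log|x|_i\le\max\gamma_i+O(1)$. Mark a time at which this maximum is attained.

For archimedean $i$ we have $|x|_i^{1/2}=O(\nu_i([0,m]))$, where $\nu_i$ is the measure $e^{\gamma_i(t)/2}dt$. Choose intervals $I_i$, one for each archimedean $i$, whose interiors are disjoint and contain no marked time, such that
$$\nu_i(I_i)\ge n^{-2}\nu_i([0,m]).$$
These exist by the moving-knife argument [DS]. Sweep from the left until the current interval carries a fraction $1/n$ of some measure not yet served, assign it to that measure, and repeat. Then cut each assigned interval at the marked times and keep its heaviest piece.

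On $I_i=[a,b]$, write $\dot\gamma(t)=\sum_p\theta_p(t)p$ as a convex combination of the vertices $p$ of the unit ball. Put
$$P^\pm(t)=\int_a^t\sum_p\theta_p\,p_i^\pm .$$
Replace $\gamma|_{I_i}$ by the path that follows each $p$ for time $\int_a^b\theta_p$, taking the vertices with $p_i>0$ first. This path has the same endpoints and has length $b-a$. Its $i$th coordinate reaches $T=\gamma_i(a)+P^+(b)$. For the original path,
$$T-\gamma_i(t)=P^+(b)-P^+(t)+P^-(t)\ge0 .$$

Suppose that $s<t$ in $I_i$ both satisfy $\gamma_i\ge T-r$. Then $P^\pm(t)-P^\pm(s)\le r$ for both signs. By admissibility, $P^++P^-$ grows at rate at least $\min_p|p_i|>0$, so $t-s=O(r)$. It follows that $\nu_i(I_i)=O(e^{T/2})$, and hence $\log|x|_i\le T+O(1)$.

After all the replacements we have a path of length at most $m$ that reaches every height $h_i(x)-O(1)$. Thus $L(h(x),\lambda(q))\le m+O(1)$. ∎

## 3. A criterion for almost convexity

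A *configuration* consists of a set $J\subset S$ and a vector $h\in[0,\infty)^n$ with $h_i=0$ for $i\notin J$. Given a configuration, put
$$f(v)=L(h,v),\qquad \Delta=\{v\in V:v_j<h_j\text{ for all }j\in J\}.$$
Call the norm *good* if there is $A$ such that the following hold for all configurations and all $r>0$.

**(Climb)** If $v\in\Delta$ and $i\in J$, there is a path of length at most $Ar$ in $\{f\le f(v)\}$ from $v$ to a point $w$ with $w\notin\Delta$ or $w_i\ge v_i+r$.

**(Join)** If $\|v-v'\|\le r$ and $h_j-v_j>Ar$ for all $j\in J$, then $v$ and $v'$ are joined by a path of length at most $Ar$ in $\{f\le\max(f(v),f(v'))\}$.

Rescaling a norm preserves goodness.

**Proposition 2.** *If $V$ has a good admissible norm, then $G$ is almost convex.*

*Proof.* Use the generating set of Proposition 1. Let $X=E\times V$ and $\Phi(x,v)=L(h(x),v)$. Map $G$ to $X$ by $(x,q)\mapsto(x,\lambda(q))$. Say that $(x,v)$ and $(x',v')$ are *$r$-close* if
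$$\|v-v'\|\le r\quad\text{and}\quad\log|x_i-x_i'|_i\le\min(v_i,v_i')+r\ \text{ for all }i.$$
The natural action of $G$ on $X$ preserves this relation. We record four properties.

1. Two points that are $r$-close to a third are $r'$-close, with $r'$ depending only on $r$.
2. For pairs in $G$, a bound on closeness is equivalent to a bound on word distance. This follows from discreteness.
3. Every point of $X$ is $O(1)$-close to an element of $G$. This follows from cocompactness.
4. The values of $\Phi$ at $r$-close points differ by an amount bounded in terms of $r$, because this is true of $v$ and of each $\max(h_i(x),v_i)$.

**Claim.** Any $r$-close points $(x,v)$ and $(x',v')$ are joined by a chain of $1$-close steps on which $\Phi\le\max(\Phi(x,v),\Phi(x',v'))$. The number of steps is bounded in terms of $r$.

We induct on
$$\kappa=2|\operatorname{supp}x|+2|\operatorname{supp}x'|+|\operatorname{supp}(x-x')|\le5n.$$
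By property 1, it suffices either to join the points directly, or to reduce $\kappa$ by moving one of them a bounded number of steps within its sublevel set.

Use the configuration $J=\operatorname{supp}x$, $h=h(x)$. Paths in $V$ give chains in $\{x\}\times V$. At a point $w\notin\Delta$, some $j\in J$ has $w_j\ge h_j$, and we can *erase* $x_j$, replacing it by $0$. This is a $0$-close step. It reduces $\kappa$ and does not increase $\Phi$.

Suppose $x\ne x'$. Exchanging the two points if necessary, choose $i$ with $x_i\ne x_i'$ and $|x_i|_i\ge|x_i'|_i$. Then $i\in J$. If $v\notin\Delta$, erase. Otherwise apply (Climb), and erase if its endpoint $w$ lies outside $\Delta$. In the remaining case,
$$w_i\ge v_i+r\ge\log|x_i-x_i'|_i.$$
Replacing $x_i$ by $x_i'$ is then a $0$-close step that reduces $\kappa$ and does not increase $\Phi$.

Suppose $x=x'$. If $h_j-v_j\le Ar$ for some $j\in J$, then either $v\notin\Delta$ or (Climb) with parameter $Ar$ leads out of $\Delta$. In both cases we erase. Otherwise (Join) applies. This proves the Claim.

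Now approximate the points of a chain by elements of $G$, and connect consecutive ones by geodesics. By properties 1–4 and Proposition 1, there is an integer $c$, **independent of $r$**, with the following property. Any $g,g'\in G$ with $d(g,g')\le r$ are joined in $B(\max(|g|,|g'|)+c)$ by a path of length bounded in terms of $r$.

We remove $c$ as in [SS, Lemma 4]. Let $g,g'\in B(R)$ with $d(g,g')\le k$. If $R\le c$, join them through the identity. Otherwise move each at most $c+1$ steps along a geodesic into $B(R-c-1)$, and apply the previous paragraph with $r=k+2c+2$. ∎

## 4. Proof of Theorem A(a)

Put
$$\|v\|=\frac1n\sum_{i<j}|v_i-v_j|,\qquad M_i(v)=\frac1n\sum_j(v_i-v_j)^+.$$
For a nonempty proper subset $T\subset S$, let $\omega_T=\mathbf 1_T-\frac{|T|}n\mathbf 1$, and write $\omega_i=\omega_{\{i\}}$. Then $\|\omega_T\|=|T|(n-|T|)/n\ge\frac12$. To *raise* or *lower* $T$ by $s$ means to add or subtract $s\omega_T$. An index $i$ is *top* if $v_i=\max_jv_j$.

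The norm is linear on each cone given by an ordering of the coordinates. The extreme rays of these cones are spanned by the $\omega_T$. So the vertices of the unit ball are rational and have no zero coordinate. Under hypothesis (a), $\Lambda$ has finite index in $c(\mathbb Z^n\cap V)$, and therefore the norm is admissible. We show that it is good.

We have $M_i(v)\ge v_i$, with equality when $i$ is top. Also
$$\sum_iM_i(v)=\|v\|,\qquad\sum_i|M_i(v)-M_i(v')|\le\|v-v'\|.\tag{1}$$
The inequality follows from $|a^+-b^+|+|a^--b^-|=|a-b|$.

**Lemma 3.** $L(h,v)=\sum_i\big(h_i+|h_i-M_i(v)|\big)$.

*Proof.* Along any competing path, $M_i$ starts at $0$, takes the value $h_i$, and ends at $M_i(v)$. Summing the variations and using (1) gives the lower bound.

For the upper bound, project the path $t\mapsto(\min(v_j,t))_j$, for $\min v\le t\le\max v$, orthogonally to $V$. It runs from $0$ to $v$. Every coordinate difference is monotone along it, so its length is $\|v\|$. At time $t=v_i$ its $i$th coordinate is $M_i(v)$.

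At that time insert an out-and-back detour in direction $\omega_i$. Since $(\omega_i)_i=\|\omega_i\|$, reaching height $h_i$ costs $2(h_i-M_i)^+$. The total is $\sum_i(M_i+2(h_i-M_i)^+)$, which equals the stated sum. ∎

By Lemma 3, each of the following moves decreases $f$ at rate $1$ per unit length.

- **(R)** Inside $\Delta$, raise a top index $j\in J$. Only $M_j=v_j<h_j$ changes.
- **(D)** Lower a set $T$ that is disjoint from $J$ and whose coordinates exceed all the others. Only the $M_i$ with $i\in T$ change, and these have $h_i=0$.

**Verification of (Climb).** Let $i\in J$. As long as no top index lies in $J$, lower the set of top indices. This decreases $f$ by (D), and it increases $v_i$.

Once some $j\in J$ is top, raise the set $\{i,j\}$. The index $j$ stays top. If $i=j$, this is (R). If $i\ne j$, then for small $s>0$,
$$f(v+s\omega_j+s\omega_i)\le f(v+s\omega_j)+s\|\omega_i\|=f(v),$$
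while $v_i$ increases by $s(1-2/n)>0$.

Throughout, $v_i$ increases at a rate bounded below in terms of $n$. Stop on leaving $\Delta$, or when $v_i$ has gained $r$.

**Verification of (Join).** If $J=\emptyset$, then $f$ is the norm and the straight segment works. Otherwise let $\mu=\max_{j\in J}v_j$. Coordinate differences at $v$ and $v'$ agree to within $2r$, because $\|w\|\ge\frac12(\max w-\min w)$.

Suppose that two consecutive coordinate values of $v$, both at least $\mu$, differ by more than $4r$. Let $T$ be the set of indices above this gap. Lower $T$ by $2r$ at both points. By (D), each value of $f$ drops by at least $r$, so the segment between the new points completes the path.

Otherwise $\max v-\mu\le4nr$. Using (D), move each point by $O(r)$ until it has a top index in $J$. Rename the new points $v,v'$, and call these indices $j,k$ respectively. Let $R$ be a large constant multiple of $r$. We take $A$ larger still, so that all the moves below stay in $\Delta$.

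By (R), moving to $v+R\omega_j$ and $v'+R\omega_k$ decreases each value of $f$ by at least $R/2$. If $j=k$, a segment finishes the path.

If $j\ne k$, obtain $\bar v$ from $v$ by raising $k$ to the level of $j$. This point is within $O(r)$ of $v$ and $v'$. Follow the polygon
$$v+R\omega_j,\quad\bar v+R\omega_j,\quad\bar v+R\omega_j+R\omega_k,\quad\bar v+R\omega_k,\quad v'+R\omega_k .$$
Its first and last sides have length $O(r)$, independently of $R$.

Along $\bar v+R\omega_j+s\omega_k$, for $0\le s\le R$, only $M_j$ and $M_k$ change. They do so at rates $-1/n$ and $(n-2)/n$, and for large $A$ they stay below $h_j$ and $h_k$. Since $n\ge3$, the function $f$ is nonincreasing in $s$. The same holds with $j$ and $k$ exchanged. Thus on the whole polygon,
$$f\le\max(f(v),f(v'))-R/2+O(r)\le\max(f(v),f(v')).$$

The norm is therefore good, and Proposition 2 applies. ∎

## 5. Proof of Theorem A(b)

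Number the places so that $3,\dots,n$ are nonarchimedean. By the unit theorem for $\{1,2\}$, the lattice $\Lambda$ contains $ce$, where $e=(1,-1,0,\dots,0)$ and $c>0$.

For $j\ge3$, the unit theorem for $\{1,2,j\}$ shows that $c^{-1}\mathbb Q\Lambda$ contains a dense subset of the plane of vectors in $V$ supported on $\{1,2,j\}$. Choose $e_j$ in this subset whose first two coordinates $p_j,p_j'$ lie in $(\frac25,\frac12)$. Write $v=se+\sum_{j\ge3}y_je_j$, so that
$$v_1=s+\sum p_jy_j,\qquad v_2=-s+\sum p_j'y_j,\qquad v_j=-(p_j+p_j')y_j .$$
The norm $\|v\|=|s|+\sum|y_j|$ is admissible. Put
$$M_1=s^++\sum p_jy_j^+,\qquad M_2=s^-+\sum p_j'y_j^+,\qquad \tilde h_j=\frac{h_j}{p_j+p_j'}.$$

**Lemma 4.** $L(h,v)=\|v\|+2(h_1-M_1)^++2(h_2-M_2)^++2\sum_{j\ge3}(\tilde h_j-y_j^-)^+$.

*Proof.* Travel from $0$ to $v$ by first increasing the positive $y_j$, then moving $s$, and then decreasing the negative $y_j$. This path reaches heights $M_1$, $M_2$ and $(p_j+p_j')y_j^-$ in coordinates $1$, $2$ and $j$. Detours along $e$, $-e$ and $-e_j$ give the upper bound.

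Conversely, suppose that the $s$-coordinate of a competing path overshoots the interval between its endpoints by $a_1$ above and $a_2$ below. Let $b_j$ and $d_j$ be the corresponding overshoots of $y_j$. The length is at least $\|v\|+2(a_1+a_2+\sum b_j+\sum d_j)$. Moreover,
$$h_1-M_1\le a_1+\sum p_jb_j,\qquad h_2-M_2\le a_2+\sum p_j'b_j,\qquad\tilde h_j-y_j^-\le d_j.$$
Since $p_j+p_j'<1$, the lower bound follows. ∎

Inside $\Delta$, the formula gives the following moves. Here raising and lowering refer to the coordinates $s$ and $y_k$.

- **(P1)** Lowering $y_k\le0$ when $k\in J$, or raising $y_k<0$ when $k\notin J$, decreases $f$ at rate $1$.
- **(P2)** Suppose $1\in J$, $s\ge0$ and all $y_k\ge0$, so that $M_1=v_1<h_1$. Raising $s$ decreases $f$ at rate $1$. Raising $y_3$ changes $f$ at rate at most $1-2p_3<\frac15$.
- **(P3)** If $1\notin J$, lowering a positive $s$ or a positive $y_k$ does not increase $f$.

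There are mirror versions in which $(1,s)$ is exchanged with $(2,-s)$. Since $f$ is $1$-Lipschitz, a move that decreases $f$ at rate $1$ *pays for* moving another coordinate at the same speed: together they do not increase $f$.

**Verification of (Climb).** For $i\ge3$ we lower $y_i$. While $y_i>0$, pay with (P1) as long as some $y_k$ is negative. Once none is, assume by symmetry that $s\ge0$, and use (P2) or (P3). Once $y_i\le0$, (P1) applies directly.

By symmetry, it remains to treat $i=2$. While some $y_k$ is negative, use (P1) to pay for lowering $s$. This increases $v_2$ at rate at least $\frac12$. Once all $y_k\ge0$, there are three cases.

- If $s\le0$, lower $s$, using the mirror of (P2).
- If $s>0$ and $1\notin J$, lower $s$ to $0$ by (P3), and continue as in the first case.
- If $s>0$ and $1\in J$, move in direction $e_3+e/5$. By (P2), $f$ does not increase. The coordinate $v_2$ increases at rate $p_3'-\frac15>\frac15$.

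All these moves have speed at most $2$, which proves (Climb).

**Verification of (Join).** The function $f$ is convex on each closed orthant. It therefore suffices to move $v$ and $v'$ into a common closed orthant by paths of length $O(r)$ along which $f$ does not increase. For large $A$, such paths stay in $\Delta$.

Say that a coordinate is in *conflict* if it has strictly opposite signs at the two points. Both of its values are then $O(r)$.

First remove the conflicts in the $y_j$, one at a time. If $j\notin J$, raise the negative value to $0$. If $j\in J$, lower the positive value to $0$ as in (Climb). These moves change another $y_k$ only when it is negative, and they never make it positive. So they create no new conflicts among the $y_k$.

Now suppose that $s>0>s'$. At each point, use any negative $y_k$ to pay for moving the $s$-coordinate towards $0$. If the conflict survives, all $y$-coordinates of both points are nonnegative.

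If $1\notin J$ or $2\notin J$, then (P3) or its mirror removes the conflict. If $1,2\in J$, then at $v$ the numbers $M_1=v_1$ and $M_2=v_2+s$ are below $h_1$ and $h_2$, because $A$ is large. Raising $y_3$ then decreases $f$ at rate $2p_3+2p_3'-1>\frac35$. This pays for lowering $s$ to $0$ at half speed.

The norm is therefore good, and Proposition 2 applies. ∎

## 6. Proof of Theorem B

Here $S$ consists of the three archimedean places, and $\tau$ acts on the plane $V$ by a cyclic permutation of coordinates. The arithmetic input is:

$(*)$ *Every nonzero vector of $\mathbb Q\Lambda$ has three distinct coordinates.*

To see this, let $q$ be a unit. In the cubic case the numbers $|q|_i^2$ are the conjugates of $q^2$. In the cyclotomic case the numbers $|q|_i$ are the conjugates of $q\bar q$, which lies in the real cubic subfield. If two conjugates of an element of a cubic field agree, that element is rational. Here it is also a positive unit, so it equals $1$ and $\lambda(q)=0$.

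Fix any finite symmetric generating set $\Sigma$ of $H$. Constants below may depend on $\Sigma$.

### The norm determined by $\Sigma$

View $g\in H$ as a map $z\mapsto x(g)+q\phi(z)$ of $K$, with $\phi\in\langle\tau\rangle$. Call $(q,\phi)$ its *linear part*, and put $\lambda(g)=\lambda(q)$. Then
$$x(gs)=x(g)+q\phi(x(s)),\qquad\lambda(gs)=\lambda(g)+\phi\lambda(s).$$
Hence a word of length $R\ge1$ with prefixes $g_0,\dots,g_R$ satisfies
$$\log|x(g_R)|_i\le\max_t\lambda(g_t)_i+2\log R+O(1).\tag{2}$$

**Lemma 5.** *There is a $\tau$-invariant norm on $V$, whose unit ball $P$ is a polygon with vertices in $\mathbb Q\Lambda$, such that:*

*(i) $\|\lambda(g)-\lambda(g')\|\le d(g,g')+O(1)$ for all $g,g'\in H$;*

*(ii) given $g$ and a linear part $(q,\phi)$, some element with that linear part lies within distance $\|\lambda(q)-\lambda(g)\|+O(1)$ of $g$.*

*Proof.* Take the Cayley multigraph of the quotient $\langle\tau\rangle$ with respect to $\Sigma$. Label the $s$-edge leaving $\phi$ by $\phi\lambda(s)$. Let $P$ be the convex hull of the mean labels of the simple directed cycles. It is invariant under $-1$ and $\tau$, and its vertices lie in $\mathbb Q\Lambda$.

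Every path decomposes into simple cycles and at most two further edges. Thus $\lambda(g')-\lambda(g)$ lies within $O(1)$ of $d(g,g')P$. Since $\lambda(H)=\Lambda$, the polygon $P$ has nonempty interior, and (i) follows.

For (ii), write $\lambda(q)-\lambda(g)$ as a nonnegative combination of two adjacent vertices of $P$. Run round the two corresponding cycles the appropriate numbers of times, rounded down. The remaining error in the linear part lies in a fixed finite set, and it can be corrected in $O(1)$ steps. ∎

### A loop with only two optimal orders

Define $L$ using the norm of Lemma 5.

**Lemma 6.** *There are $h\in(0,\infty)^3$, a triangle $a_1a_2a_3$ in $V$ of perimeter $\ell$, a linear functional $\rho$ and a number $\eta>0$ such that:*

*(i) $(a_i)_i=h_i>(a_j)_i$ for $j\ne i$;*

*(ii) $0$ lies in the open segment $(a_3,a_1)$, and $\rho(a_1)>0$;*

*(iii) $L(h,w)\ge\ell$ whenever $\rho(w)=0$ and $\|w\|\le\eta$.*

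*Proof.* Let $\beta=\max_{w\in P}(w_2-w_1)$, and put $r_{ij}(w)=(w_j-w_i)/\beta$ for $i\ne j$. By the symmetries of $P$, all six functionals have norm $1$. Let
$$C_{ij}=\{w\ne0:r_{ij}(w)=\|w\|\}.$$
On $C_{ij}$ we have $w_j\ge w_k\ge w_i$, where $k$ is the third index. The set $C_{ij}$ is the cone on a face of $P$, and by $(*)$ the inequalities are strict at the vertices of that face. Therefore
$$w_j>w_k>w_i\quad\text{on }C_{ij}.\tag{3}$$
In particular, the six cones are pairwise disjoint.

Let $b_1,b_2,b_3\in V$ satisfy $(b_i)_i\ge1$. The perimeter of this triangle is at least
$$r_{12}(b_2-b_1)+r_{23}(b_3-b_2)+r_{31}(b_1-b_3)=\frac3\beta\sum_i(b_i)_i\ \ge\ \frac9\beta=:\ell.\tag{4}$$
Call such a triangle *minimal* if its perimeter is $\ell$.

Minimal triangles exist. A vector of $C_{12}$ and its two cyclic permutations sum to zero, so they are the sides of a triangle. Scale it to perimeter $\ell$. The identity in (4) gives $\sum(b_i)_i=3$, so we can translate it to make each $(b_i)_i=1$.

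In any minimal triangle, $(b_i)_i=1$ and $b_j-b_i\in C_{ij}\cup\{0\}$. The vertices are distinct, because $b_i=b_j$ would put $b_k-b_i$ in $C_{ik}\cap C_{jk}$. By (3), $(b_j)_i<1$ for $j\ne i$. The minimal triangles thus form a compact set.

Let $Z_{ij}=Z_{ji}$ be the compact set of points $z$ such that
$$\|b_i-z\|+\|z-b_j\|=\|b_i-b_j\|$$
for some minimal triangle $b$. Such a point satisfies $z-b_i\in C_{ij}\cup\{0\}$.

The functional $\theta(w)=w_1-w_2$ is positive on $C_{31}$ and negative on $C_{32}$. Choose a minimal triangle $a$ maximizing $\theta(a_3)$. Then $\theta\le\theta(a_3)$ on $Z_{32}$, while $\theta>\theta(a_3)$ on the open segment $(a_3,a_1)$. So this segment misses $Z_{32}$.

Also $a_3\notin Z_{12}$. Otherwise, for some minimal $b$, the triangle $b_1b_2a_3$ would have perimeter $2\|b_1-b_2\|\le\ell$. It would be minimal, and $a_3-b_1$ would lie in both $C_{13}$ and $C_{12}$.

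We can therefore choose $z\in(a_3,a_1)$ outside $Z_{12}\cup Z_{32}$. All coordinates of $z$ are less than $1$.

A loop based at $z$ that visits the half-planes $\{v_i\ge1\}$, $\{v_j\ge1\}$, $\{v_k\ge1\}$ in that order has length at least $\ell$. Equality forces $z\in Z_{ik}$. The least length in each order is attained. Hence there is $\eta>0$ such that every order other than $123$ and $321$ requires length at least $\ell+\eta$.

Put $\rho=r_{31}$. Consider a path from $z$ to $z+w$ that visits all three half-planes, where $\rho(w)=0$ and $\|w\|\le\eta$. If it visits them in order $123$, at points $b_1,b_2,b_3$, then by (4) its length is at least
$$\rho(b_1-z)+r_{12}(b_2-b_1)+r_{23}(b_3-b_2)+\rho(z+w-b_3)\ge\ell.$$
The same estimate applied to the reversed path handles the order $321$. In any other order, closing up the path shows that its length is at least $\ell+\eta-\|w\|\ge\ell$.

Translate $z$ to the origin and put $h_i=1-z_i$. ∎

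### Failure of almost convexity

As in [CFGT], we traverse a long loop in both directions and stop just before the end. We need one general observation.

**Lemma 7.** *If $(H,\Sigma)$ is almost convex, then any $g,g'\in B(R)$ with $d(g,g')\le m$ are joined in $B(R)$ by a path that stays within $O(m)$ of $g$.*

*Proof.* A geodesic from $g$ to $g'$ lies in $B(R+m)$. Suppose we have a path from $g$ to $g'$ in $B(R'+1)$, with $R'\ge R$. Replace each vertex of length $R'+1$ by a neighbour in $B(R')$. Consecutive vertices are now at distance at most $3$, so almost convexity joins them in $B(R')$. The new path lies within $N(3)+1$ of the old one. Repeat this $m$ times. ∎

Take the data of Lemma 6. Let $T$ be large, let $m=\lfloor\sqrt T\rfloor$, and let $u=a_1/\|a_1\|$. Use Lemma 5(ii) to follow the closed polygon
$$0,\quad mu,\quad Ta_1,\quad Ta_2,\quad Ta_3,\quad -mu,\quad 0 .$$
This gives a word $W_1W_2W_3$ with trivial linear part, having prefixes whose images under $\lambda$ are within $O(1)$ of the listed points. Here $W_1$ and $W_3$ correspond to the first and last sides and have length at most $m+O(1)$. The word $W_2$ has length at most $T\ell-2m+O(1)$.

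The word represents translation by some $x_0\in\mathcal O$. Inserting a fixed word for $z\mapsto z+1$ at the corner $Ta_i$ adds to $x_0$ a unit $q_i$ with $\lambda(q_i)=Ta_i+O(1)$. At least one of $x_0$ and $x_0+q_i$ has $i$th absolute value at least $|q_i|_i/4$. Decide accordingly whether to make the insertion at each corner.

By Lemma 6(i), $|q_j|_i$ is exponentially smaller than $|q_i|_i$ for $j\ne i$. So after these insertions in $W_2$, the word represents a translation $t$ with
$$\log|x(t)|_i\ge Th_i-O(1)\qquad(i=1,2,3).\tag{5}$$

Let $\iota\in H$ be the map $z\mapsto-z$. Then $\iota t^{-1}=t\iota$. Put
$$g=W_1W_2=tW_3^{-1},\qquad g'=\iota W_3^{-1}W_2^{-1}=t\iota W_1 .$$
Both elements lie in $B(R)$ for some $R=T\ell-m+O(1)$, and both lie within $m+O(1)$ of $t$. Moreover,
$$\lambda(g)=-mu+O(1),\qquad\lambda(g')=mu+O(1).$$

Suppose that $(H,\Sigma)$ is almost convex. The function $\rho\circ\lambda$ changes sign along the path from $g$ to $g'$ given by Lemma 7. So there is $g''\in B(R)$ with $d(t,g'')=O(m)$ such that $w=\lambda(g'')$ satisfies $\rho(w)=O(1)$ and $\|w\|=O(m)$. By Lemma 6(iii), homogeneity and the Lipschitz property of $L$,
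$$L(Th,w)\ge T\ell-O(1).$$

On the other hand, $x(g'')=x(t)+x(t^{-1}g'')$. By (2), the second term has absolute value at most $e^{O(m)}$ at each place of $S$. Hence (5) also holds for $g''$.

By (2) again, a geodesic word for $g''$ has, for each $i$, a prefix whose image under $\lambda$ has $i$th coordinate at least $Th_i-O(\log T)$. Join $0$, these three images in their order of occurrence, and $w$ by segments. Lemma 5(i) gives
$$L(Th,w)\le R+O(\log T)=T\ell-m+O(\log T).$$
The two bounds give $m=O(\log T)$, which is false for large $T$. This proves Theorem B. ∎

## 7. Proof of the Main Theorem

**(1)** Let $K_1=\mathbb Q(\sqrt[3]2,\zeta_3)$, and let $S$ be its three complex places. The numbers $\epsilon_j=\zeta_3^j\sqrt[3]2-1$, for $j=0,1,2$, are units with product $1$. At each place one of them is real and the other two are complex conjugates. Each is real at exactly one place.

The vectors $\lambda(\epsilon_j)$ are therefore the three permutations of
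$$\log(\sqrt[3]2-1)\cdot(2,-1,-1).$$
They span a finite-index subgroup of $\Lambda$, so hypothesis (a) holds. By Theorem A, the group
$$G_1=\mathcal O_{K_1}\rtimes\langle\epsilon_0,\epsilon_1\rangle\cong\mathbb Z^6\rtimes\mathbb Z^2$$
is almost convex. It has exponential growth because $\epsilon_0$ acts on $\mathbb Z^6$ with an eigenvalue off the unit circle.

**(2)** Let $K$ be a global function field of characteristic $p$, and let $|S|=m+1$. Hypothesis (a) holds with $c=\log p$, so $\mathcal O\rtimes\mathcal O^\times$ is almost convex.

By Bux's theorem [Bux], the upper triangular subgroup of $SL_2(\mathcal O)$ is of type $F_{|S|-1}$ and not of type $FP_{|S|}$. Its quotient by $\{\pm1\}$ is $\mathcal O\rtimes(\mathcal O^\times)^2$, which has finite index in $\mathcal O\rtimes\mathcal O^\times$. So the latter group has the same finiteness properties. Baumslag's group is the case $K=\mathbb F_2(t)$, $S=\{0,1,\infty\}$.

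**(3)** Apply Theorem A(b) with $K=\mathbb Q$ and $S=\{\infty,p_1,\dots,p_k\}$.

**(4)** Let $K_2=\mathbb Q(\zeta_7)$. Both $K_1$ and $K_2$ are totally complex of degree $6$. Hence $G_1$ and $G_2=\mathcal O_{K_2}\rtimes\mathcal O_{K_2}^\times$ are cocompact lattices in the same connected Lie group
$$\mathbb C^3\rtimes\{q\in(\mathbb C^\times)^3:|q_1q_2q_3|=1\}.$$
They are therefore quasi-isometric. The polycyclic group $H$ of Theorem B for $K_2$ contains $G_2$ with index $3$, so it too is quasi-isometric to $G_1$. The group $G_1$ is almost convex, while $H$ has no almost convex generating set. ∎

**A remaining question.** These results do not decide whether $\mathcal O_K\rtimes\mathcal O_K^\times$ is almost convex for a totally real cubic field $K$. By Theorem B, a positive answer for one cyclic cubic field would show that having an almost convex generating set is not even a commensurability invariant.
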